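\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\rr}{\varrho}
\newcommand{\ep}{\epsilon}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\q}{\langle q\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[2-D compressible hyperbolic liquid crystals]{Global regularity and growth of Sobolev norms for the 2-D Ericksen--Leslie compressible hyperbolic liquid crystal model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Global regularity, compressible liquid crystal, wave map, N-wave, growth of Sobolev norms}

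\begin{abstract}
We study the compressible Navier--Stokes equations on $\R^2$ coupled with an undamped wave map into $\mathbb S^2$, when sound and director waves have different speeds. Small compactly supported data in any Gevrey class give global smooth solutions. In contrast with the three-dimensional and the incompressible models, a nonconstant director never scatters. Its energy is asymptotic to an explicit positive multiple of $(\log t)^{-1/3}$, and its profile converges to the N-wave of a cubic conservation law. If the director takes values in a great circle, then $\log\|\nabla^2d(t)\|_{L^2}$ grows like $(\log t)^{1/3}$. The proof combines vector fields of all orders with a nonlocal asymptotic system on the light cone.
\end{abstract}
\maketitle

\section{Introduction}

In the theory of Ericksen \cite{Er} and Leslie \cite{Le}, a nematic liquid crystal is described by its density $\rho$, its velocity $u$ and a director $d\in\mathbb S^2$. When rotational inertia is retained, the director obeys a wave equation. With one elastic constant, and without Leslie stress or kinematic transport, the compressible model is
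\begin{equation}\label{sys}
\left\{\begin{aligned}
&\p_t\rho+\dv(\rho u)=0,\\
&\rho\dot u+\nabla P(\rho)=Lu+\dv T,\qquad T=\tfrac12|\nabla d|^2I-\nabla d\odot\nabla d,\\
&\rho\ddot d-\Delta d=(|\nabla d|^2-\rho|\dot d|^2)d .
\end{aligned}\right.
\end{equation}
A dot stands for $\p_t+u\cdot\nabla$, and $(\nabla d\odot\nabla d)_{ij}=\p_id\cdot\p_jd$. The viscous term is $Lu=\dv\Sigma(u)$, where $\Sigma(u)=\mu\nabla u+(\nu-\mu)(\dv u)I$ and $\nu\ge\mu>0$.

Local classical solutions of the hyperbolic Ericksen--Leslie system were constructed by Jiang and Luo \cite{JL} for incompressible flow, and by Jiang, Luo and Tang \cite{JLT} for compressible flow. Their global results need a damping term in the director equation. Without damping, small data global regularity in three dimensions is due to Cai and Wang \cite{CW} and Huang, Jiang, Luo and Zhao \cite{HJLZ1} in the incompressible case. The latter authors treated \eqref{sys} on $\R^3$ in \cite{HJLZ2}, which is the starting point of this paper. There the Sobolev norms stay bounded and the director scatters.

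In two dimensions waves decay only like $t^{-1/2}$, and the coupling is critical. For the incompressible model with $d\in\mathbb S^1$, Huang, Jiang and Zhao \cite{HJZ} proved almost global existence, and X.~Wang \cite{W} proved global existence and scattering. Wang uses a null structure: the leading part of $\dv T$ is a gradient, and the pressure removes it. In a compressible fluid this gradient drives a compression wave which travels with the director wave, so the null structure is lost.

We prove global regularity for \eqref{sys} on $\R^2$ and determine the long time behavior, which is quite different from that in the works above.

\subsection{The main theorems}
Let $x\in\R^2$ and $u\in\R^2$. We assume that $P$ is real analytic near $1$ and that
\begin{equation}\label{nonres}
c^2:=P'(1)>0,\qquad \beta:=1-c^2\ne0 .
\end{equation}
This includes all the pressure laws $P=a\rho^\gamma$, $a>1$, $\gamma\ge1$, of \cite{JLT,HJLZ2}. The data are $(\rho,u,d,\dot d)|_{t=0}=(\rho_0,u_0,d_0,d_1)$, with $|d_0|=1$ and $d_0\cdot d_1=0$. Fix $d_*\in\mathbb S^2$.

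\begin{theorem}\label{thm1}
Assume \eqref{nonres}, and let $\sigma>1$, $A\ge1$. Suppose that $f_0=(\rho_0-1,u_0,d_0-d_*,d_1)$ is supported in $\{|x|\le A\}$ and satisfies
\begin{equation}\label{data}
\|\nabla^kf_0\|_{L^2}\le\ep_0A^k(k!)^\sigma\qquad\text{for all }k\ge0 .
\end{equation}
If $\ep_0$ is small enough, depending on $\mu,\nu,P,\sigma,A$, then \eqref{sys} has a unique global smooth solution, and
\[
(1+t)^{1/2}\|(\dot d,\nabla d)\|_{L^\infty}+(1+t)\|(\nabla\rho,\nabla u)\|_{L^\infty}+(1+t)^{2/5}\|(\rho-1,u)\|_{L^2}\lesssim\ep_0 .
\]
\end{theorem}

In the next statement $(r,\theta)$ are polar coordinates.

\begin{theorem}\label{thm2}
For these solutions the limit
\[
\Lambda(\theta)=\lim_{t\to\infty}t^{1/2}\int_0^\infty|\p_rd(t,r,\theta)|\,dr
\]
exists and is continuous. It vanishes identically only if $d\equiv d_*$. Moreover
\begin{equation}\label{law}
\lim_{t\to\infty}(\log t)^{1/3}\int_{\R^2}\frac{\rho|\dot d|^2+|\nabla d|^2}{2}\,dx=\frac{3|\beta|^{1/3}}{2^{5/3}}\int_0^{2\pi}\Lambda(\theta)^{4/3}\,d\theta .
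\end{equation}
With $s=\log t$, for every $\theta$ the function $z\mapsto s^{1/3}t^{1/2}|\p_rd|(t,t+s^{1/3}z,\theta)$ converges in $L^1\cap L^2$ to
\begin{equation}\label{Nwave}
\mathcal N(z)=\Big(\frac{4\beta z}{3}\Big)^{1/2}\quad\text{if }0<\beta z<\Big(\frac{27\beta^2\Lambda(\theta)^2}{16}\Big)^{1/3},\qquad \mathcal N(z)=0\quad\text{otherwise.}
\end{equation}
\end{theorem}

\begin{theorem}\label{thm3}
For these solutions $\|\nabla^2d(t)\|_{L^2}\le\exp(C(\log t)^{1/3})$ for large $t$. Suppose in addition that $d_0,d_1$ take values in a fixed plane through the origin, and that $(d_0,d_1)\not\equiv(d_*,0)$. Then there is $C'>0$, depending on the data, such that for large $t$
\[
\|\nabla^2d(t)\|_{L^2}\ge\exp\big(C'(\log t)^{1/3}\big).
\]
\end{theorem}

Thus viscosity eventually removes all the energy of the undamped director. At the same time every nonconstant circle-valued director develops corners at $t=\infty$, so the equilibrium is not Lyapunov stable in $H^k$ for any $k\ge2$. The case $c=1$ is not considered here. We do not know whether finitely many derivatives suffice in \eqref{data}.

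\subsection{Main ideas}
\emph{The asymptotic system.} Let $q=r-t$ and $s=\log t$. Near the light cone $d\times\p_rd\approx t^{-1/2}w$, while $\rho-1$ and the radial velocity are both close to $t^{-1}U$, where
\begin{equation}\label{asy}
2\p_sw+\p_q(Uw)=0,\qquad \nu\p_qU+\beta U=\tfrac12|w|^2 .
\end{equation}
This system dissipates $\int|w|^2dq$ and keeps $w$ bounded. However $\p_qU$ is negative near the zeros of $w$, so characteristics converge there and $\p_qw$ grows. This resembles the blowup at infinity studied by Alinhac \cite{A2} and Lindblad \cite{Li}; see Yu \cite{Y} for a scalar equation in two dimensions. Logarithmic energy decay is known for semilinear waves with an explicit cubic damping \cite{KMS}.

\emph{Energy estimates.} The linearization of \eqref{asy} contains the unbounded coefficient $\p_qw$, so the direct energy estimate does not close at a fixed order. A good unknown in the sense of Alinhac \cite{A2} removes this coefficient, but the passage from \eqref{sys} to \eqref{asy} loses derivatives. We therefore split the order $k$ of differentiation at a small power of $t$. Below this threshold a lost derivative costs a power of $k$, which is paid for by the decay of the errors. Above it, a shrinking Gevrey radius (as in \cite{LO}) gives a damping $k/t$ which dominates the bad coefficient.

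\emph{Long time behavior.} We prove the one-sided bound $\p_qU\lesssim1/s$ and then rescale, following Escobedo, V\'azquez and Zuazua \cite{EVZ}. For Oleinik estimates and N-wave limits in other nonlocal conservation laws with exponential kernels, see \cite{C1,C2}.

\subsection{Notations}
We write $\tau=t+2$, $q=r-t$ and $\q=(1+q^2)^{1/2}$. The polar frame is $e_r,e_\theta$, and $u^r,u^\theta$ are the components of $u$ in it. The $L^p(\R^2)$ norm is $\|\cdot\|_p$, and $\|\cdot\|_{[\ell]}$ is the $L^2$ norm on $\{|q|\ge\ell\}$. Tensors carry the Euclidean norm. The Littlewood--Paley projections are $\Pi_\lambda$ and $\Pi_{\le\lambda}$, with $\lambda$ dyadic. Since \eqref{data} weakens as $\sigma$ grows, we assume $\sigma\ge2$.

\subsection{Outline}
Section 2 sets up the norms and the bootstrap. Section 3 proves decay estimates with small losses, and Section 4 uses \eqref{asy} to sharpen them. Section 5 closes the energy estimates. Theorems \ref{thm2} and \ref{thm3} are proved in Section 6.

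\section{Preliminaries and the main proposition}

\subsection{The unknowns and the norms}
Set
\[
\rr=\rho-1,\quad v=(\rr,u),\qquad \psi=d\times\dot d,\quad p_i=d\times\p_id,\quad y=(\psi,p).
\]
Then $|\psi|=|\dot d|$, $\p_id=p_i\times d$, $T_{ij}=\frac12|p|^2\delta_{ij}-p_i\cdot p_j$, and
\begin{equation}\label{yeq}
\rho\dot\psi=\dv p,\qquad \dot p_i-\p_i\psi=-\p_iu_jp_j+2\psi\times p_i,\qquad \curl p=2p_1\times p_2 .
\end{equation}
With $\pi=\rho u$ and $V=(\rr,\pi)$, the conservative forms are
\begin{gather}
\p_t(\rho\psi)-\dv p=-\dv(\rho u\psi),\quad \p_tp_i-\p_i(\rho\psi)=-\p_i(\rr\psi+u_jp_j)+2(\psi-u_jp_j)\times p_i,\label{ycons}\\
\p_t\rr+\dv\pi=0,\qquad\p_t\pi+c^2\nabla\rr-L\pi=\dv(T+T_1),\label{Vcons}
\end{gather}
where $T_1=-\rho u\otimes u-(P(\rho)-P(1)-c^2\rr)I-\Sigma(\rr u)$. The director energy density $E=\frac12(\rho|\psi|^2+|p|^2)$ satisfies
\begin{equation}\label{Eeq}
\p_tE+\dv(Eu-\psi\cdot p)=T:\nabla u .
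\end{equation}

The good components of $y$ are $Gy=(\psi+p^r,p^\theta)$. The quadratic forms
\begin{equation}\label{null}
\psi\times p_i,\qquad p_1\times p_2,\qquad|\psi|^2-|p|^2,\qquad T+\tfrac12|p|^2I-|p|^2e_\theta\otimes e_\theta
\end{equation}
vanish when $Gy=0$. Hence their polarizations at $(y,y')$ are $O(|y||Gy'|+|Gy||y'|)$.

Let $S=t\p_t+r\p_r$. Let $\Omega$ be the Lie derivative along $\p_\theta$; it does not act on the $\R^3$ index of $y$. For $a=(\alpha,i,j)\in\mathbb N^3$ put
\[
Z^a=\nabla^\alpha S^i\Omega^j,\quad Z^a_\pm=\nabla^\alpha(S\pm1)^i\Omega^j,\quad f^a=Z^af,\quad k=|a|=\alpha+i+j,\quad[a]=\alpha+2i+2j .
\]
Here $\nabla^\alpha$ is the full tensor of spatial derivatives of order $\alpha$. We write $a^+=a+(1,0,0)$, and $Z^{\le n}f$ for the family of $f^a$ with $|a|\le n$. For $\p\in\{\p_t,\p_1,\p_2\}$,
\[
Z_+^a\p=\p Z^a,\qquad Z^a\p=\p Z_-^a,\qquad Z_\pm^a(fg)=\sum_{b\le a}\binom ab f^b\,Z_\pm^{a-b}g,
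\]
where the tensor products are symmetrized.

Let $h(n)=\int_0^n\min(1,z/N^3)\,dz$. This function is convex and $1$-Lipschitz. Define
\[
M_a(t)=R^{[a]}(k!)^\sigma\tau^{\kappa h([a]+N)},\qquad \vartheta_k(t)=(k+2)\,\tau^{\kappa\min(1,(k+1)/N)},\qquad\delta=\tfrac12\kappa h(1).
\]

\emph{Order of the constants.} The letter $m$ denotes integers which depend only on $\sigma$ and may increase, finitely many times, from line to line. We take $N$ large in terms of these integers and $\kappa=1/(400N)$. Then we take $R$ large, and finally $\ep$ small. Implicit constants may depend on $N$ and $R$, unless we say otherwise.

We work on an interval $[0,t_*]$ and with $|a|\le K$, where $K$ is any integer which is large in terms of $t_*$ and $N$. No constant depends on $t_*$, $K$, $a$ or $\ep$. Set
\[
\|f\|_X^2=\sum_{|a|\le K}M_a^{-2}\|f^a\|_2^2 .
\]
For any norm, or for a pointwise value, we write
\[
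\|f\|\preceq\Theta\quad\text{if}\quad\|f^a\|\lesssim\ep\,\Theta\,\vartheta_k^mM_a\quad\text{for all }|a|\le K-m .
\]
In both notations, weights, $G$ and $\Pi_\lambda$ are applied after $Z^a$.

\subsection{Some analysis tools}
Directly from the definition, for $1\le l\le i$,
\begin{equation}\label{comm}
\binom il M_{a-(0,l,0)}\le\frac{R^{-2l}}{l!}\,\tau^{-2\delta}M_a .
\end{equation}
So $Z^a_\pm-Z^a$ is of lower order and gains the factor $2R^{-2}\tau^{-2\delta}$. Suppose that such a term occurs on the right of a linear estimate, in the norm being estimated, with a constant $C_0\log\tau$ where $C_0$ does not depend on $R$. For large $R$ it can then be removed by induction on $i$. We will say that it is \emph{absorbed by} \eqref{comm}.

\begin{lemma}\label{calc}
\emph{(i)} A bound $\|f\|\preceq\Theta$ persists if $Z^a$ is replaced by $Z_\pm^a$, or composed on either side with a bounded number of the fields $\nabla,S,\p_\theta$. A factor $\log\tau$ in $\Theta$ may be dropped.

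\emph{(ii)} H\"older's inequality holds for the relation $\preceq$, and a product gains an extra factor $\ep$. Both \emph{(i)} and \emph{(ii)} remain true if $M_a$ is replaced by $(k+1)^{m_0}M_a$, with $m$ independent of $m_0$.

\emph{(iii)} If $\|f\|_\infty\preceq\Theta$, then for every $k_0$,
\[
\sum_{k_0<|a|\le K}M_a^{-2}\Big(\sum_{|b|\le k/2}\binom ab\|f^b\|_\infty\|g^{a-b}\|_2\Big)^2\lesssim(\ep\Theta\tau^{\kappa m})^2\sum_{k_0/2<|a|\le K}M_a^{-2}\|g^a\|_2^2 .
\]

\emph{(iv)} Let $\|\rr\|_\infty\preceq\Theta\le\tau^{-1/2}$, and let $Q(\rr)=O(\rr^2)$ be analytic. Then $\|Q(\rr)\|_\infty\preceq\Theta^2$ and $\|Q(\rr)\|_X\lesssim\ep\Theta\tau^{\kappa m}\|\rr\|_X$.
\end{lemma}

\begin{proof}
A bounded shift of $a$ multiplies $M_a$ by at most $C\vartheta_k^m$. Commuting a field with $\nabla^\alpha$ costs $C(k+1)$, and $\log\tau\lesssim\vartheta_k$. With \eqref{comm} this gives (i).

By convexity of $h$, for $|b|=l$,
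\begin{equation}\label{prod}
M_bM_{a-b}\le\binom kl^{-\sigma}\tau^{\kappa/(2N)}M_a,\qquad\sum_{|b|=l}\binom ab=\binom kl .
\end{equation}
For $l\le k/2$ we have $\binom kl^{1-\sigma}\le2^{-l}$, which absorbs any power of $l+1$. This proves (ii). With Young's inequality for sequences it also proves (iii).

For (iv), let $|f|_\sharp=\sup_{|a|\le K-m}\|f^a\|_\infty/((k+1)^mM_a)$. The same computation gives $|fg|_\sharp\le C\tau^\kappa|f|_\sharp|g|_\sharp$ and $\|fg\|_X\le C\tau^\kappa(|f|_\sharp\|g\|_X+|g|_\sharp\|f\|_X)$. Since $\tau^\kappa|\rr|_\sharp\lesssim\ep$, we can sum the power series of $Q$.
\end{proof}

We use two standard Sobolev inequalities. For $r=|x|\ge2$, and for $B=\R^2$ or $B=\{r\le t/2\}$ with $t\ge2$,
\begin{align}
|f(x)|&\lesssim r^{-1/2}\|Z^{\le2}f\|_{L^2(\{x':||x'|-r|\le1\})},\label{sob1}\\
\|f\|_{L^\infty(B)}&\lesssim\tau^{-1}\|f\|_{L^2(B)}+\log\tau\,\|\nabla f\|_{H^1(B)} .\label{sob2}
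\end{align}
The solution operator of the homogeneous linear part of \eqref{Vcons} has a symbol bounded by $Ce^{-|\xi|^2t/C}$ for bounded $|\xi|$; see \cite{HZ}. Thus $\nabla^l\Pi_{\le1}$ times this operator has norm
\begin{equation}\label{semi}
\lesssim\tau^{-l/2}\ \text{ from }L^2\text{ to }L^2,\qquad\lesssim\tau^{-(l+1)/2}\ \text{ from }L^1\text{ to }L^2 .
\end{equation}

The next lemma is a form of the Klainerman--Sideris estimate \cite{KS}.

\begin{lemma}\label{KS}
For $y=(\psi,p)$ let $F=(\p_t\psi-\dv p,\ \p_tp-\nabla\psi,\ \curl p)$. If $2\le\ell\le t/2$, then
\begin{gather*}
\|\nabla y\|_{[\ell]}\lesssim\ell^{-1}\big(\|Z^{\le1}y\|_{[\ell/2]}+t\|F\|_{[\ell/2]}\big),\\
|\p_rGy|\lesssim t^{-1}|Z^{\le1}y|+|F|\qquad\text{for }r\ge t/2 .
\end{gather*}
\end{lemma}

\begin{proof}
Since $t\p_t=S-r\p_r$, the expressions $r\p_r\psi+t\dv p$, $r\p_rp+t\nabla\psi$ and $t\curl p$ are $O(|Z^{\le1}y|+t|F|)$. For $r\ge t/2$, the same then holds for $(r\pm t)\p_r(\psi\pm p^r)$, for $t\p_rp^\theta$ and for $tr^{-1}\p_\theta y$. This proves both claims in that region.

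Now let $\chi=\chi(r/t)$ equal $1$ for $r\le t/2$ and $0$ for $r\ge3t/4$. From $\|\nabla(\chi p)\|_2^2=\|\dv(\chi p)\|_2^2+\|\curl(\chi p)\|_2^2$ we get
\[
\|\chi\nabla y\|_2\le\tfrac34\|\chi\nabla y\|_2+C\big\|t^{-1}|Z^{\le1}y|+|F|\big\|_{L^2(r\le3t/4)} .\qedhere
\]
\end{proof}

\begin{lemma}\label{cacc}
Let $\p_t\rr+\dv\pi=0$ and $\p_t\pi+c^2\nabla\rr-L\pi=\dv H$. Let $2\le\ell\le t/2$, and let the cutoff $\chi=\chi(q/\ell)$ equal $1$ for $|q|\ge\ell$ and $0$ for $|q|\le\ell/2$. Then, with a constant depending only on $\mu,\nu,c$,
\[
\|\chi\nabla V\|_2+\|\chi\nabla^2\pi\|_2\lesssim\ell^{-1/2}\|Z^{\le2}V\|_{[\ell/2]}+\|\chi H\|_2+\|\chi\nabla H\|_2 .
\]
\end{lemma}

\begin{proof}
Test the system with $\chi^2(c^2\rr,\pi)$, its gradient with $\chi^2\nabla(c^2\rr,\pi)$, and the second equation with a small multiple of $\chi^2\nabla\rr$. As in \cite{MN}, the sum controls the square of the left side. Apart from the terms with $H$, there are two kinds of errors. Those in which $\chi$ is differentiated are $O(\ell^{-1}\|Z^{\le2}V\|_{[\ell/2]}^2)$. The other is $\frac d{dt}\int f\,dx$, where $f$ is $\chi^2$ times a quadratic form in $(V,\nabla V)$. It obeys the same bound, because $t\frac d{dt}\int f\,dx=\int(S+2)f\,dx$.
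\end{proof}

\subsection{The main bootstrap proposition}
Define
\begin{gather*}
D_a=\|\nabla u^a\|_2^2+\|\nabla\langle\nabla\rangle^{-1}\rr^a\|_2^2+\|\q^{-3/5}Gy^a\|_2^2,\\
\DD=\sum_{|a|\le K}M_a^{-2}\Big(D_a+\frac{k+1}\tau\|(v^a,y^a)\|_2^2\Big).
\end{gather*}

\begin{proposition}\label{main}
Suppose that a smooth solution with data as in Theorem \ref{thm1} satisfies
\begin{equation}\label{boot}
\|(v,y)(t)\|_X^2+\int_0^t\DD\,dt'\le\ep^2\qquad\text{for }t\in[0,t_*].
\end{equation}
Then the left side of \eqref{boot} is $\lesssim\ep_0^2+\ep^3$.
\end{proposition}

The local theory is the standard one for symmetric hyperbolic-parabolic systems; see \cite{JLT}. There is a unique smooth solution, and it continues while $\|\rr\|_\infty$ stays small and $(v,y)$ stays bounded in $H^4$. Energy estimates with polynomial weights show that $(v,y)$ stays in the Schwartz class. So the left side of \eqref{boot}, a finite sum, is continuous in $t$.

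At $t=0$ the fields $\nabla,S,\Omega$ have affine coefficients. Hence \eqref{data} gives $\|Z^a(v,y)(0)\|_2\lesssim\ep_0C(A,\sigma)^k(k!)^\sigma$, and $\|(v,y)(0)\|_X\lesssim\ep_0$ for large $R$. Take $\ep$ to be a large multiple of $\ep_0$. Then Proposition \ref{main} gives global existence by continuity. The decay in Theorem \ref{thm1} is contained in \eqref{dv} and \eqref{sharp} below.

In Sections 3--5 we assume \eqref{boot}.

\section{Decay of density, velocity field and director}

\begin{proposition}\label{decay}
For $2\le\ell\le t/2$,
\begin{gather}
\|v\|_2\preceq\tau^{-1/2},\qquad\|v\|_\infty\preceq\tau^{-1},\qquad\|\nabla v\|_{L^\infty(|q|\ge\ell)}\preceq\tau^{-1}\ell^{-1/2},\label{dv}\\
\|y\|_{[\ell]}\preceq\ell^{-3/5},\quad|y|\preceq\tau^{-1/2}\q^{-3/5},\quad|Gy|\preceq\tau^{-3/2},\quad\|y\|_{L^\infty(r\le t/2)}\preceq\tau^{-8/5}.\label{dy}
\end{gather}
The bounds which do not involve $\ell$ hold for all $t\in[0,t_*]$.
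\end{proposition}

\begin{proof}
For bounded $t$ the bounds follow from Sobolev embedding and the support property in Step 1. In time integrals we use that $\vartheta_k$ and $M_a$ increase with $t$.

\textbf{Step 1. First bounds.} By \eqref{boot}, $\|(v,y)\|_2\preceq1$. The function $I(t)=\|\nabla v^a\|_2^2$ satisfies
\[
I(t)\lesssim t^{-1}\int_{t/2}^t\big(I+|t'I'|\big)\,dt',\qquad tI'=\int(S+2)|\nabla v^a|^2dx .
\]
The dissipation in \eqref{boot}, together with \eqref{sob2} and \eqref{sob1}, therefore gives
\begin{equation}\label{free}
\|\nabla v\|_2+\|v\|_\infty+\|y\|_{L^\infty(r\ge t/2)}\preceq\tau^{-1/2}.
\end{equation}
By Lemma \ref{calc}(iv), factors which are analytic functions of $\rr$ can now be ignored. By \eqref{Eeq}, $y$ is supported in $\{r\le A+2t\}$.

Let $g(y)=|Gy|$ for $r\ge t/2$ and $g(y)=|y|$ for $r<t/2$. We make the auxiliary assumption
\begin{equation}\label{aux}
\tau^{1/4}\|v^a\|_2+\tau^{10/7}\|g(y^a)\|_\infty+\tau^{-4/7}\|y^a\|_1\le\ep^{1/2}(k+1)^{m_0}M_a,\qquad|a|\le K-2 .
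\end{equation}
In Steps 2 and 3, $\preceq$ refers to the weight $(k+1)^{m_0}M_a$, and $m$ is independent of $m_0$. We use \eqref{aux} only in terms which are at least quadratic, so that a factor $\ep$ is always recovered. Note that \eqref{free} and \eqref{aux} give $y$ the decay $\tau^{-1/2}$ in $L^\infty(\R^2)$.

\textbf{Step 2. The bound $\|v\|_2\preceq\tau^{-1/2}$.} As in \cite{W}, we subtract from the fluid a quadratic function of the wave. Here it is provided by the conservation laws.

Write $\RR$ for any expression such that $Z_+^a\RR=\dv R_1+R_0$ with
\[
\|R_1\|_2+\|R_0\|_1\lesssim\ep\tau^{-1}\vartheta_k^m(k+1)^{m_0}M_a .
\]
By \eqref{free}, terms of the forms $\dv(vyy)$ and $(\nabla v)yy$ are of this type. Let $J=-\rho\psi\cdot p$. Using $(\dv T)_i=-p_i\cdot\dv p$, we obtain from \eqref{Eeq} and \eqref{yeq}
\[
\p_tE+\dv J=\RR,\qquad\p_tJ=\dv T-\tfrac12\nabla(\rho|\psi|^2)+\RR .
\]
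Next apply Leibniz' rule and then \eqref{null}. The terms $O(|y|g(y))$ go into $R_1$. What remains is $\chi|p|^2e_\theta\otimes e_\theta$, where $\chi(r/t)$ equals $1$ for $r\ge t/2$ and $0$ for $r\le t/4$. Its divergence goes into $R_0$, because $\dv(fe_\theta\otimes e_\theta)=r^{-1}(\p_\theta f\,e_\theta-fe_r)$. Hence
\[
\dv T=-\tfrac12\nabla E+\RR,\qquad\p_tJ=-\nabla E+\RR .
\]
Since $\beta=1-c^2\neq0$, the pair $V'=(\rr',\pi')=V-(E,J)/(2\beta)$ solves
\[
\p_t\rr'+\dv\pi'=\RR,\qquad\p_t\pi'+c^2\nabla\rr'-L\pi'=\tfrac1{2\beta}LJ+\dv T_1+\RR .
\]
Here $\|(E,J)\|_2+\|T_1\|_1\preceq\tau^{-1/2}$, and the data have compact support. Apply $Z^a_+$, Duhamel's formula and \eqref{semi}. The integrals which occur are
\[
\int_0^t\langle t-t'\rangle^{-1}\langle t'\rangle^{-1/2}dt'+\int_0^t\langle t-t'\rangle^{-1/2}\langle t'\rangle^{-1}dt'\lesssim\tau^{-1/2}\log\tau .
\]
The commutator $L(Z_-^a-Z^a)\pi'$ leads to the first integral and is absorbed by \eqref{comm}. So $\|\Pi_{\le1}V'\|_2\preceq\tau^{-1/2}$. The high frequencies of $V$ are covered by \eqref{free}, and the claim follows.

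\textbf{Step 3. The director.} By \eqref{yeq}, the source $F$ of Lemma \ref{KS} consists of terms $v\nabla y$, $y\nabla v$ and the first two forms in \eqref{null}. By Step 2 and \eqref{aux},
\[
\|F\|_2\preceq\tau^{-1},\qquad\|F\|_1\preceq\tau^{-1/2},\qquad\text{and hence}\quad\|\nabla y\|_{[\ell]}\preceq\ell^{-1}.
\]
The linear part of \eqref{ycons} generates a unitary group on $\dot H^{-3/4}$. Its sources are $\preceq\tau^{-1}$ in that space. Indeed $\|vy\|_{H^1}\preceq\tau^{-1}$, and the null forms have size $\tau^{3/7}\tau^{-10/7}$ in $L^{8/7}\subset\dot H^{-3/4}$. Thus $\|(\rho\psi,p)\|_{\dot H^{-3/4}}\preceq1$.

Compare $y^a$ with its mollification at a scale $\lambda\in[1,\ell/2]$. This shows that
\begin{equation}\label{moll}
\|\nabla y\|_{[\ell/2]}\preceq\Theta\quad\Longrightarrow\quad\|y\|_{[\ell]}\preceq\lambda^{-3/4}+\lambda\Theta .
\end{equation}
With $\lambda\approx\ell^{4/7}$ we get $\|y\|_{[\ell]}\preceq\ell^{-3/7}$. By \eqref{sob1}, Step 2 and \eqref{aux}, it follows that $t\|F\|_{[\ell]}\preceq\ell^{-3/7}$. Lemma \ref{KS} now gives $\|\nabla y\|_{[\ell]}\preceq\ell^{-10/7}$. Then \eqref{moll} with $\lambda\approx\ell^{4/5}$ gives
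\[
\|y\|_{[\ell]}\preceq\ell^{-3/5}.
\]
Summing over dyadic shells gives $\|y\|_1\preceq\tau^{1/2}$, and \eqref{sob1} gives $|y|\preceq\tau^{-1/2}\q^{-3/5}$ for $r\ge t/2$.

Consequently $\|F\|_{[t/4]}\preceq\tau^{-8/5}$. Lemma \ref{KS} and \eqref{sob2} yield $|y|\preceq\tau^{-8/5}$ for $r\le t/2$. For $r\ge t/2$, integrate the second bound of Lemma \ref{KS} from $r=\infty$ and use Sobolev embedding in $\theta$. The $L^1$ bounds on $y$ and $F$ give
\[
|Gy|\preceq\tau^{-2}\tau^{1/2}+\tau^{-1}\tau^{-1/2}.
\]
This proves \eqref{dy}.

\textbf{Step 4. Removal of \eqref{aux}.} Suppose first that $(k+2)^m\le\tau^{1/28}$. Then $k\le K-m$, and Steps 2 and 3 bound the left side of \eqref{aux} by
\[
C\ep\tau^{-1/14}\vartheta_k^m(k+1)^{m_0}M_a\lesssim\ep(k+1)^{m_0}M_a .
\]
Otherwise $\tau\le(k+2)^{28m}$. Then \eqref{boot}, Sobolev embedding and the support property give the bound $C\ep\tau^{10/7}\vartheta_k^mM_a\lesssim\ep(k+1)^{43m}M_a$. With $m_0=43m$, \eqref{aux} holds at $t=0$ and is strictly improved, so it holds on $[0,t_*]$. From now on $m_0$ is included in $m$.

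\textbf{Step 5. Pointwise decay of the fluid.} Apply Lemma \ref{cacc} to $V^a$; the viscous commutator is absorbed by \eqref{comm}. We have $\|T\|_{[\ell]}\preceq\tau^{-1/2}\ell^{-6/5}$ and $\|T_1\|_2\preceq\tau^{-1}$. Therefore
\[
\|\nabla V\|_{[\ell]}\preceq(\tau\ell)^{-1/2}.
\]
By \eqref{sob1} and \eqref{sob2} this gives $\|v\|_\infty\preceq\tau^{-1}$, and the last bound in \eqref{dv} for $r\ge t/2$.

Now $\|T_1\|_2\preceq\tau^{-3/2}$. Lemma \ref{cacc}, applied to $\nabla V^a$, gives $\|\nabla^2V\|_{[t/2]}\preceq\tau^{-3/2}$. By \eqref{sob2}, $|\nabla v|\preceq\tau^{-3/2}$ for $r\le t/2$.
\end{proof}

\section{Bounds on the profile}

In this section $t\ge t_0=100$ and $\ell=t^{1/4}$. We use the coordinates $(s,q,\theta)$ with $s=\log t$, so that $S=\p_s+q\p_q$. On functions of these variables $Z^a$ means $\p_q^\alpha S^i\p_\theta^j$. The bounds of Section 3 hold for the polar components of $v$ and $y$ with these fields, since $|\p_r^\alpha f|\le|\nabla^\alpha f|$. Conversely,
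\begin{equation}\label{polar}
|\nabla^\alpha f|\le|\p_r^\alpha f|+\alpha r^{-1}|\p_\theta\nabla^{\alpha-1}f| .
\end{equation}

From now on $\|\cdot\|$ is the supremum over $\theta$ of the norm of $L^1_q\cap L_q^\infty$. The operator $\KK=(\nu\p_q+\beta)^{-1}$ is a convolution with a one-sided exponential. Both $\KK$ and $\p_q\KK$ are bounded on $L^1_q$ and on $L^\infty_q$. They also preserve the relation $\preceq$, since the commutator with $S$ is absorbed by \eqref{comm}.

\subsection{The asymptotic system}
Fix a cutoff $\chi$ of Gevrey class $3/2$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define
\[
w_0=\tfrac12r^{1/2}(p^r-\rho\psi),\qquad w=\chi(q/\ell)w_0,\qquad U=\tfrac12\KK|w|^2 .
\]

\begin{lemma}\label{reduce}
For $q\in\R$,
\begin{equation}\label{weq}
2\p_sw+\p_q(Uw)=f,\qquad\nu U_q+\beta U=\tfrac12|w|^2,\qquad\|f\|\preceq t^{-1/40}.
\end{equation}
For $|q|\le2\ell$,
\begin{equation}\label{approx}
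|t\rr-U|+|tu^r-U|+|tu^\theta|\preceq t^{-1/8},\qquad|p^r-r^{-1/2}w_0|+|\psi+r^{-1/2}w_0|+|p^\theta|\preceq t^{-3/2}.
\end{equation}
\end{lemma}

\begin{proof}
We work in $|q|\le4\ell$, and $O(\cdot)$ is meant in the sense of $\preceq$. The second bound in \eqref{approx} follows from Proposition \ref{decay}.

In the variables $(t,r)$ we have $\p_t+\p_r=t^{-1}(S-q\p_r)$. So in \eqref{Vcons} we may replace $\p_t$ by $-\p_r$, with error $O(\ell t^{-2})$. Terms with a factor $r^{-1}$, the tensor $T_1$, and the parts of $T$ containing $p^\theta$ are $O(t^{-2})$. Hence each of
\[
\pi^r-\rr,\qquad\nu\p_r\pi^r+\pi^r-c^2\rr-\tfrac12|p^r|^2,\qquad\mu\p_r\pi^\theta+\pi^\theta
\]
has radial derivative $O(\ell t^{-2})$. Each is also $O(t^{-1})$ in $L^\infty_\theta L^2_q$, by Proposition \ref{decay}. So each is $O(t^{-1}\ell^{-1/2}+\ell^2t^{-2})=O(t^{-9/8})$.

Moreover $|w_0|^2-|w|^2=O(\ell^{-6/5})$. With $\tilde\chi=\chi(q/2\ell)$ we obtain, on the whole line,
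\[
(\nu\p_q+\beta)(\tilde\chi t\pi^r-U)=O(t^{-1/8}),\qquad(\mu\p_q+1)(\tilde\chi t\pi^\theta)=O(t^{-1/8}).
\]
Inverting these operators proves the first bound in \eqref{approx}.

Now subtract the first equation of \eqref{ycons} from the radial component of the second. The null form is $O(t^{-2})$, and we find
\[
(\p_t+\p_r)(p^r-\rho\psi)+r^{-1}p^r+\p_r\big((2u^r-\rr)p^r\big)=O(t^{-2}).
\]
Therefore $2\p_sw_0+\p_q\big(t(2u^r-\rr)w_0\big)=O(t^{-1/2})$. By \eqref{dy}, $w_0$ is $O(1)$ in $L^1_q\cap L^\infty_q$, and it is $O(\ell^{-1/10})$ in this norm on $|q|\ge\ell$. Multiply by $\chi(q/\ell)$ and use \eqref{approx}. The largest error comes from differentiating the cutoff, and it is $O(\ell^{-1/10})=O(t^{-1/40})$.
\end{proof}

Introduce the weights
\[
Y_a=(k+1)^mR^{[a]}(k!)^\sigma\tau^{\kappa h([a])},\qquad\eta=\tfrac1{50},
\]
with $m$ at least as large as the values used so far. In time they grow more slowly than $M_a$. Since $\kappa(N+m)\le1/200$,
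\begin{equation}\label{gain}
\tau^{-1/40}\vartheta_k^mM_a\lesssim\tau^{-\eta}Y_a .
\end{equation}
In particular $\|f^a\|\lesssim\ep\tau^{-\eta}Y_a$. Directly from \eqref{weq} we also have $\|f\|+\|f_q\|\lesssim\ep t^{-\eta}$.

\begin{lemma}\label{zero}
$\|w\|\lesssim\ep$, $\ \|U\|+\|U_q\|\lesssim\ep^2$, and $\|w_q\|\lesssim\ep t^{C\ep}$.
\end{lemma}

\begin{proof}
The conservative form of \eqref{weq} gives the $L^1$ bound for $w$. Next,
\[
\frac d{ds}\int|w|^2dq=-\nu\int U_q^2\,dq+\int f\cdot w\,dq,
\]
so $|U|\lesssim\int|w|^2dq\lesssim\ep^2$. Hence $U_q>0$ wherever $|w|>C\ep$. As $(2\p_s+U\p_q)w=-U_qw+f$, we get $|w|\lesssim\ep$. The bounds on $U$ follow. Finally, differentiate \eqref{weq} in $q$ and use $U_{qq}=\p_q\KK(w\cdot w_q)$. This gives
\begin{equation}\label{wq}
\tfrac d{ds}\|w_q\|\lesssim\|w\|_{L^\infty}^2\|w_q\|+\|f_q\|,
\end{equation}
and the last claim follows.
\end{proof}

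\subsection{Higher order bounds}
The next lemma treats the linearized system by means of a good unknown.

\begin{lemma}\label{good}
Suppose $2\p_sz+\p_q(Uz+Bw)=g_1$ and $(\nu\p_q+\beta)B=w\cdot z+g_2$. Then
\[
\|z(t)\|\lesssim t^{C\ep}\Big(\|z(t_0)\|+\int_{t_0}^t\big(\|g_1\|+\|g_2\|\big)\frac{dt'}{t'}\Big).
\]
\end{lemma}

\begin{proof}
Solve $(2\p_s+U\p_q)\zeta=B+U_q\zeta$ with $\zeta(t_0)=0$. Put $\tilde z=z+\p_q(\zeta w)$ and $\tilde B=B+U_q\zeta$. By \eqref{weq}, $(2\p_s+U\p_q)(\zeta w)=Bw+\zeta f$. Hence
\begin{gather*}
2\p_s\tilde z+\p_q(U\tilde z)=g_1+\p_q(\zeta f),\qquad(2\p_s+U\p_q)\zeta=\tilde B,\\
(\nu\p_q+\beta)\tilde B=w\cdot\tilde z+(\nu U_q-|w|^2)\zeta_q+g_2 .
\end{gather*}
The coefficient $w_q$ has disappeared. By Lemma \ref{zero}, the quantity $I=\|\tilde z\|+\|\zeta\|+\|\zeta_q\|$ satisfies $dI/ds\lesssim\ep I+\|g_1\|+\|g_2\|$. Also $\|z\|\lesssim(1+\|w_q\|)I$.
\end{proof}

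\begin{proposition}\label{prof}
For $|a|\le K-m$ we have $\|w^a\|\le C_*\ep Y_a$ and $\|U^a\|+\|\p_qU^a\|\le\ep Y_a$, with $C_*$ independent of $a$.
\end{proposition}

\begin{proof}
We use induction on $n=[a]$. The case $n=0$ is Lemma \ref{zero}. By convexity, and because $h(3)-2h(2)=h(1)$,
\begin{equation}\label{strict}
h(n_1)+h(n_2)\le h(n)-h(1)\quad\text{if}\quad\begin{cases}n_1+n_2=n,\ n_1,n_2\ge1,\ \text{ or}\\ n_1+n_2=n+1,\ n_1,n_2\ge2.\end{cases}
\end{equation}
Apply $Z^a$ to the second equation of \eqref{weq}. By \eqref{strict}, the induction hypothesis, and the analogues of \eqref{comm} and \eqref{prod} for $Y_a$,
\begin{equation}\label{Ua}
(\nu\p_q+\beta)U^a=w\cdot w^a+g_2,\qquad\|g_2\|\le(CC_*^2\ep^2+2\nu R^{-2}\ep)\,\tau^{-\delta}Y_a .
\end{equation}
The first equation becomes
\[
2\p_sw^a+\sum_{b+b'=a^+}\binom{a^+}{b}U^bw^{b'}=f^a-(Z_-^{a^+}-Z^{a^+})(Uw).
\]
Move to the right side all terms with $[b],[b']\ge2$. If $\alpha\ge1$ and $n\ge2$, move also the term $(\alpha+1)U^aw_q$; in that case $U^a=\p_qU^{a-(1,0,0)}$ is controlled by the induction hypothesis. Call the resulting right side $g_1$.

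For $1\le l\le(k+1)/2$ we have $\binom{k+1}l\ge(k+1)2^{l-1}/l$, and so
\[
(k+1)^\sigma\sum_{1\le l\le(k+1)/2}(l+1)^m\binom{k+1}l^{1-\sigma}\lesssim k+1 .
\]
The terms of $(Z_-^{a^+}-Z^{a^+})(Uw)$ have order at most $k$ and weight at most $n-1$. Their binomial coefficients also cost a factor $k+1$. With \eqref{strict} we conclude that
\[
\|g_1\|\lesssim\big(\ep+C_*\ep^2(k+1)\big)\tau^{-\delta}Y_a .
\]
The function $\tau^{-\delta}Y_a$ is a power of $\tau$ with exponent $\kappa h(n)-\delta\gtrsim k+1$. So integration against $dt/t$ gains a factor $(k+1)^{-1}$. Also $\|w^a(t_0)\|\lesssim\ep Y_a(t_0)$.

If $\alpha=0$, the equation is $2\p_sw^a+\p_q(Uw^a+U^aw)=g_1$. We apply Lemma \ref{good}; its loss $t^{C\ep}$ is compensated by $\tau^{-\delta}$.

If $\alpha\ge1$, the remaining terms are $U\p_qw^a$, $(\alpha+1)U_qw^a$ and $(\p_qU^a)w$. By \eqref{Ua},
\[
\tfrac d{ds}\|w^a\|\lesssim\ep^2(k+1)\|w^a\|+\|g_1\|+\|g_2\|,
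\]
and we apply Gronwall's inequality.

In both cases $\|w^a\|\le C(\ep+C_*^2\ep^2)Y_a$, with $C$ independent of $C_*$. This closes the induction for $w$ if $C_*\ge2C$ and $\ep$ is small. Then \eqref{Ua} closes it for $U$, since $R$ is large.
\end{proof}

\begin{corollary}\label{cor}
For $t\in[0,t_*]$, with the Cartesian fields and $|a|\le K-m$,
\begin{gather}
\tau^{1/2}\|y\|_\infty+\tau\|\nabla v\|_\infty+\tau\|\q^{-1}v\|_\infty\lesssim\ep,\label{sharp}\\
\|y^a\|_2+\tau^{1/2}\|y^a\|_\infty+\tau\|v^a\|_{L^\infty(|q|\le t^{1/4})}\lesssim\ep Y_a .\label{refined}
\end{gather}
\end{corollary}

\begin{proof}
For $t\le t_0$ use Sobolev embedding. For $|q|\ge\ell$ use Proposition \ref{decay} and \eqref{gain}. For $|q|\le\ell$ use \eqref{approx}, Lemma \ref{zero} and Proposition \ref{prof}. The errors in \eqref{approx} and \eqref{polar} are covered by \eqref{gain}.
\end{proof}

\section{Energy estimates}

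\subsection{The fluid near the light cone}
We first need an estimate which loses no derivatives.

\begin{lemma}\label{trace}
$\|\q^{-3/5}v\|_X\lesssim\DD^{1/2}+\ep\tau^{-1/2+\kappa m}$.
\end{lemma}

\begin{proof}
On every circle centered at $0$ we have $\int|f|^2\le2\|f\|_2\|\nabla f\|_2$. Hence $\|\q^{-3/5}f\|_2^2\lesssim\|f\|_2\|\nabla f\|_2$. By duality, $\|\Pi_\lambda f\|_2\lesssim\lambda^{1/2}\|\q^{3/5}f\|_2$.

Frequencies above $1$ are controlled by $\DD^{1/2}$, and frequencies below $1/\tau$ contribute $\ep\tau^{-1/2}$. Also $\|V-v\|_X\lesssim\ep\tau^{-1+\kappa m}$. So it suffices to prove
\[
\lambda^{1/2}\|\Pi_\lambda V\|_X\lesssim\ep\tau^{-1/2+\kappa m},\qquad1/\tau\le\lambda\le1 .
\]
By Lemma \ref{calc}(iii), (iv) and Proposition \ref{decay}, we have $\lambda^{-1/2}\|\Pi_\lambda T\|_X\lesssim\ep\tau^{-1/2+\kappa m}$ and $\|\Pi_\lambda T_1\|_X\lesssim\ep\tau^{-1+\kappa m}$. In Duhamel's formula for \eqref{Vcons}, the data and these sources contribute at most
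\[
C\ep\lambda^{3/2}e^{-\lambda^2t/C}+C\ep\tau^{\kappa m}\int_0^te^{-\lambda^2(t-t')/C}\big(\lambda^2\langle t'\rangle^{-1/2}+\lambda^{3/2}\langle t'\rangle^{-1}\big)dt'\lesssim\ep\tau^{-1/2+\kappa m}.
\]
The viscous commutator is absorbed by \eqref{comm}.
\end{proof}

\subsection{Proof of Proposition \ref{main}}
\textbf{Step 1. The energy inequality.} Let $\varsigma=1/\rho-1$ and $\tilde v=(v,\varsigma)$. Define $Q$ by $Q(0)=0$ and $Q'(\rr)=P'(\rho)/\rho-c^2$. By Lemma \ref{calc}(iv), $\tilde v$ obeys all the bounds proved for $v$. Applying $Z_+^a$ to the equations gives
\begin{align*}
(\p_t+u\cdot\nabla)\rr^a+\dv u^a&=F_1^a,&\p_tu^a+c^2\nabla\rr^a-Lu^a&=H^a+L(Z_-^a-Z^a)u,\\
(\p_t+u\cdot\nabla)\psi^a-\rho^{-1}\dv p^a&=F_2^a,&(\p_t+u\cdot\nabla)p^a-\nabla\psi^a&=F_3^a .
\end{align*}
Here
\[
H^a=\dv T^a-\nabla Z^aQ(\rr)+\sum_{b\le a}\binom ab\Big(\varsigma^b\dv(\Sigma(u)+T)^{a-b}-u^b\cdot\nabla u^{a-b}\Big),
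\]
and $F^a=(F^a_1,F^a_2,F^a_3)$ satisfies $|F^a|\lesssim\mathrm I_a+\mathrm{II}_a$ with
\begin{align*}
\mathrm I_a&=\sum_{0\ne b\le a}\binom ab|\tilde v^b||\nabla(v,y)^{a-b}|,\\
\mathrm{II}_a&=|\rr||\nabla u^a|+\sum_{b\le a}\binom ab|\nabla u^b||y^{a-b}|+|Z_+^a(\psi\times p)| .
\end{align*}

We use Alinhac's ghost weight \cite{A1}, $W(q)=1+\int_{-\infty}^q\langle z\rangle^{-6/5}dz$. With a small $\delta_0=\delta_0(\mu,\nu,c)$, put
\[
E_a=\int c^2|\rr^a|^2+|u^a|^2+\delta_0\,u^a\cdot\nabla\langle\nabla\rangle^{-2}\rr^a+W\big(\rho|\psi^a|^2+|p^a|^2\big)\,dx\approx\|(v^a,y^a)\|_2^2 .
\]
On differentiating, viscosity produces the first term of $D_a$ and the cross term produces the second. The weight produces $-\int W'|Gy^a|^2$, which gives the third. The transport terms are $O(\ep\tau^{-1}E_a+\ep\tau^{-1/2}D_a^{1/2}E_a^{1/2})$, by \eqref{sharp} and \eqref{dv}.

Let $\|H\|_*=\inf\{\|H_1\|_2+\tau^{1/2}\|H_0\|_2:H=\dv H_1+H_0\}$. Then, with $C_0=C_0(\mu,\nu,c)$,
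\begin{align*}
\frac{dE_a}{dt}+\frac{D_a}{C_0}\le{}& C\ep\tau^{-1}E_a+C\|F^a\|_2E_a^{1/2}+C\|H^a\|_*(D_a+\tau^{-1}E_a)^{1/2}\\
&+C_0\|\nabla(Z_-^a-Z^a)u\|_2^2 .
\end{align*}
Divide by $M_a^2$ and sum. The last term is absorbed by \eqref{comm}, and $M_a'/M_a\gtrsim(k+1)/\tau$. So $\mathcal E=\sum M_a^{-2}E_a$ satisfies
\begin{equation}\label{ener}
\frac{d\mathcal E}{dt}+\frac{\DD}C\lesssim\sum_aM_a^{-2}\|F^a\|_2E_a^{1/2}+\DD^{1/2}\Big(\sum_aM_a^{-2}\|H^a\|_*^2\Big)^{1/2}.
\end{equation}
We will show that the right side is $\lesssim\ep\DD+\ep^3\tau^{-1-\delta}$, which proves the proposition. We split the sums at
\[
k_0=2N^3\tau^{\kappa m_1},
\]
where $m_1$ is chosen in Step 2.

\textbf{Step 2. The orders $k>k_0$.} By the definition of $\DD$,
\begin{equation}\label{CK}
\sum_{|a|>k_0/2}M_a^{-2}E_a\lesssim\tau^{1-\kappa m_1}\DD .
\end{equation}

Consider first the terms of $\mathrm I_a$ with $|b|=1$. They are at most $k|\tilde v^b||(v,y)^{a'}|$, where $a'=(a-b)^+$ has order $k$. If $Z^b=\nabla$, then $a'=a$ and $|\tilde v^b|\lesssim\ep/\tau$ by \eqref{sharp}. If $Z^b$ is $S$ or $\Omega$, then \eqref{dv} gives
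\[
|\tilde v^b|\lesssim\ep\tau^{-1+\kappa(2m+1)/N}\le\ep\tau^{-1+\kappa},
\]
while $M_{a'}\le\tau^{-\kappa}M_a$ because $[a']=[a]-1\ge N^3$. So these terms contribute $O(\ep\DD)$ to \eqref{ener}.

For the other terms of $F^a$ we bound the $L^2$ norms in $\ell^2(M_a^{-2})$.
\begin{itemize}
\item In $\mathrm I_a$ with $2\le l=|b|\le k/2$, the extra derivative costs $k^\sigma$. As $\sigma\ge2$, we have $k^\sigma\binom kl^{1-\sigma}\lesssim l^{2\sigma}2^{-l}$. So \eqref{prod} and \eqref{dv} give the bound $\ep^2\tau^{-1+\kappa m}$.
\item In $\mathrm I_a$ with $|b|>k/2$, we use Lemma \ref{calc}(iii), the bounds $|\nabla v|\preceq\tau^{-1}$ and $|\nabla y|\preceq\tau^{-1/2}\q^{-3/5}$, and Lemma \ref{trace}.
\item In $\mathrm{II}_a$ we put the factor of lower order in $L^\infty$, and use \eqref{null} for the last term. When this factor decays only like $\tau^{-1/2}$, the other one is of the form $\nabla u^{b}$ or $\q^{-3/5}Gy^{b}$, and it is controlled by $\DD$.
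\end{itemize}
In all cases the norm is $\lesssim\ep\tau^{-1/2+\kappa m}(\DD^{1/2}+\ep\tau^{-1/2})$. Choose $m_1=2m+2$. By \eqref{CK}, the contribution to \eqref{ener} is at most
\[
C\ep\tau^{-\kappa}(\DD^{1/2}+\ep\tau^{-1/2})\DD^{1/2}\lesssim\ep\DD+\ep^3\tau^{-1-2\kappa}.
\]

We turn to $H^a$. In the terms with $\varsigma^b$ and $|b|\le k/2$ we move the derivative, writing $\varsigma^b\dv\Xi=\dv(\varsigma^b\Xi)-\Xi\nabla\varsigma^b$. Lemma \ref{calc}(iii), (iv) and Proposition \ref{decay} then give
\[
\Big(\sum_{k>k_0}M_a^{-2}\|H^a\|_*^2\Big)^{1/2}\lesssim\ep\tau^{-1/2+\kappa m}\Big[\Big(\sum_{k>k_0/2}M_a^{-2}E_a\Big)^{1/2}+\DD^{1/2}\Big].
\]
Here we used $\tau^{-1/2}\|(v,y)\|_X\le\DD^{1/2}$. We include this value of $m$ in the choice of $m_1$. By \eqref{CK}, the right side is then $\lesssim\ep\DD^{1/2}$.

\textbf{Step 3. The orders $k\le k_0$.} Here we can afford to lose derivatives. For products of $\tilde v$ and $y$ on $|q|\le t^{1/4}$, and for $T$, use \eqref{refined} and the superadditivity of $h$.

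By Proposition \ref{decay}, the other terms gain at least $\tau^{-3/20}$. Indeed, $\|vy\|_{[t^{1/4}]}\preceq\tau^{-1-3/20}$, while the null form and all terms with two fluid factors, or with $\varsigma$ and $T$, are $\preceq\tau^{-3/2}$ in $L^2$. So \eqref{gain} applies to them. Altogether, after increasing $m$ in $Y_a$,
\[
\tau\|F^a\|_2+\tau^{1/2}\|H^a\|_*\lesssim\ep^2Y_{a^+},\qquad\frac{Y_{a^+}}{M_a}\lesssim(k+1)^m\tau^{-\kappa(h([a]+N)-h([a]+1))}.
\]
For $k\le N^3$ this ratio is $\lesssim\tau^{-2\delta}$. For $N^3<k\le k_0$ it is $\lesssim k_0^m\tau^{-\kappa(N-1)}$, and there are $O(k_0^3)$ such indices.

Neither $m$ nor $m_1$ depends on $N$, so we may assume $N\ge m_1(m+2)+2$. Then the ratios have $\ell^2$ norm $\lesssim\tau^{-\delta}$. Their contribution to \eqref{ener} is
\[
\lesssim\ep^3\tau^{-1-\delta}+\ep^2\tau^{-1/2-\delta}\DD^{1/2}\lesssim\ep\DD+\ep^3\tau^{-1-\delta}.
\]
This proves Proposition \ref{main}, and hence Theorem \ref{thm1}.\qed

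\section{Long time behavior}

All the estimates above now hold for all times. By \eqref{dy} and \eqref{approx},
\begin{equation}\label{transfer}
\begin{gathered}
\|t^{1/2}p^r-w\|\lesssim t^{-\eta},\qquad\int E\,dx=\iint|w|^2dq\,d\theta+O(t^{-\eta}),\\
t^{-1/2}\int\rho\psi\,dx=-\iint w\,dq\,d\theta+O(t^{-\eta}),
\end{gathered}
\end{equation}
where $p^r$ is extended by zero to $q<-t$. So it remains to study \eqref{weq}. The substitution $(q,U)\mapsto(-q,-U)$ changes the sign of $\beta$. We may therefore assume $\beta>0$. Then $U\ge0$, and $\beta\KK$ is a convolution with a probability density.

\subsection{A one-sided estimate}
\begin{lemma}\label{ole}
Uniformly in $q$ and $\theta$, we have $U_q\le C/s$ and $U+|U_q|+|w|^2\le Cs^{-2/3}$.
\end{lemma}

\begin{proof}
Let $D=\p_s+\frac12U\p_q$, and let $\Phi=\frac\nu2U_q^2+\beta UU_q$. From \eqref{weq},
\[
D(\nu U_q+\beta U)=-U_q(\nu U_q+\beta U)+O(e^{-\eta s}).
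\]
Since $\p_qDU=DU_q+\frac12U_q^2$, this says $DU=-\KK\Phi+O(e^{-\eta s})$. Hence
\begin{equation}\label{ric}
\nu DU_q=-\nu U_q^2-\beta UU_q+\beta\KK\Phi+O(e^{-\eta s}).
\end{equation}

Suppose $U_q$ has a positive maximum $\omega$ at $q_0$. Put $U_0=U(q_0)$ and $\bar U=U-U_0$. The identity $\nu\KK\p_q=1-\beta\KK$ gives $2\nu\KK(\bar UU_q)=-\beta\KK(\bar U^2)$ at $q_0$. So at $q_0$,
\[
2\nu\KK\Phi=\KK\big[(\nu U_q+\beta U_0)^2-\beta^2U_0^2-\beta^2\bar U^2\big].
\]
Because $\nu U_q+\beta U\ge0$, we have $-\beta\bar U\le\nu U_q+\beta U_0\le\nu\omega+\beta U_0$ everywhere. The bracket is therefore at most $(\nu\omega+\beta U_0)^2-\beta^2U_0^2$. Thus $\beta\KK\Phi(q_0)\le\frac\nu2\omega^2+\beta U_0\omega$, and \eqref{ric} gives
\[
d\omega/ds\le-\tfrac12\omega^2+Ce^{-\eta s}.
\]
Comparison with $C/s$ proves the first claim.

Let $U_{\max}=\max_qU$. The one-sided bound gives $\int U\,dq\gtrsim sU_{\max}^2$. On the other hand, by the $L^1$ bound on $w$,
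\[
2\beta\int U\,dq=\int|w|^2dq\lesssim\max_q|w|\lesssim(U_{\max}+s^{-1})^{1/2}.
\]
Hence $U_{\max}\lesssim s^{-2/3}$. The other bounds follow from the second equation of \eqref{weq}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
The function $n=|w|$ satisfies $|2\p_sn+\p_q(Un)|\le|f|$ almost everywhere. So $\int n\,dq$ converges, uniformly in $\theta$, at the rate $e^{-\eta s}$. Since $|p^r|=|\p_rd|$, \eqref{transfer} shows that the limit is $\Lambda(\theta)$. In particular $\Lambda$ is continuous.

If $\Lambda\equiv0$, then $\int E\,dx\lesssim t^{-\eta}$. But \eqref{Eeq} and \eqref{sharp} give $\int E(t)\,dx\gtrsim\tau^{-C\ep}\int E(0)\,dx$. So $E(0)\equiv0$, and $d\equiv d_*$.

Fix $\theta$. For $\lambda\to\infty$ set
\[
n_\lambda(s,q)=\lambda n(\lambda^3s,\lambda q),\qquad U_\lambda(s,q)=\lambda^2U(\lambda^3s,\lambda q).
\]
By Lemma \ref{ole},
\[
n_\lambda^2+U_\lambda\le Cs^{-2/3},\qquad\p_qU_\lambda\le C/s,\qquad\tfrac12n_\lambda^2-\beta U_\lambda=\nu\lambda^{-1}\p_qU_\lambda .
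\]
For $s$ in a compact subset of $(0,\infty)$, the functions $U_\lambda(s)$ are thus bounded in $BV_{loc}$, and $n_\lambda-(2\beta U_\lambda)^{1/2}\to0$ in $L^2_{loc}$. The equation for $n$ gives weak equicontinuity in $s$.

We also have tightness. The function $w(s_1)$ has compact support. Characteristics move a distance at most $Cs^{1/3}$ up to time $s$. The mass created by $f$ after time $s_1$ is $O(e^{-\eta s_1})$.

Hence every sequence $\lambda\to\infty$ has a subsequence along which $n_\lambda$ converges in $C_{loc}((0,\infty);L^1(\R))$. The limit $\bar n\ge0$ has mass $\Lambda(\theta)$, is supported in $|q|\le Cs^{1/3}$, and satisfies
\begin{equation}\label{cl}
\p_s\bar n+\frac1{4\beta}\p_q\bar n^3=0,\qquad\p_q\bar n^2\le C/s .
\end{equation}

We check that $\bar n$ is an entropy solution. Let a subscript $\iota$ denote convolution in $q$, at scale $\iota$, with an even mollifier which decreases on $[0,\infty)$. Put $\Xi=(\bar n^3)_\iota-(\bar n_\iota)^3\ge0$. Locally in $s>0$, \eqref{cl} gives $\p_q\bar n_\iota\le C\iota^{-1/2}$. It also gives $\int\Xi\,dq\lesssim\iota$, since $\bar n^2\in BV$ and $|n_1-n_2|^2\le|n_1^2-n_2^2|$ for $n_1,n_2\ge0$. For a smooth convex entropy $\varphi$, the entropy production of $\bar n_\iota$ is
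\[
\frac1{4\beta}\Big(\varphi''(\bar n_\iota)\,\Xi\,\p_q\bar n_\iota-\p_q\big(\varphi'(\bar n_\iota)\Xi\big)\Big).
\]
The first term has positive part $O(\iota^{1/2})$ in $L^1_{loc}$, and the second tends to zero in distributions. This proves the entropy inequalities.

We now use the theorem of Liu and Pierre \cite{LP}. Let the flux be locally Lipschitz, zero at $0$, and nonnegative on $[0,\infty)$. Then there is at most one nonnegative entropy solution which is bounded in $L^1$, is bounded for $s$ away from $0$, and converges narrowly to a given finite measure as $s\to0$.

Here the measure is $\Lambda(\theta)$ times the Dirac mass at $0$. The function $s^{-1/3}\mathcal N(q/s^{1/3})$ is such a solution: it is a centered rarefaction followed by an admissible shock, and it has mass $\Lambda(\theta)$. So $n_\lambda(1,\cdot)\to\mathcal N$ in $L^1$. By the uniform bound, the convergence holds in $L^2$ as well. Finally,
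\[
\int\mathcal N^2dz=3\cdot2^{-5/3}|\beta|^{1/3}\Lambda(\theta)^{4/3}.
\]
Dominated convergence in $\theta$ and \eqref{transfer} give \eqref{law} and the convergence of the profile.\qed

\subsection{Proof of Theorem \ref{thm3}}
By \eqref{wq} and Lemma \ref{ole}, $\|w_q\|\lesssim e^{Cs^{1/3}}$. We have $|\p_rp^r|\le|\nabla^2d|\lesssim|\nabla p|+|p|^2$. So \eqref{dy}, \eqref{approx} and \eqref{polar} give
\begin{equation}\label{H2}
1+\|\nabla^2d\|_2^2\approx1+\iint|w_q|^2dq\,d\theta .
\end{equation}
This proves the upper bound. Now let the data lie in a plane.

\textbf{Step 1. The profile changes sign.} By uniqueness and reflection symmetry, $d$ stays in the plane. Then $y$ and $w$ are multiples of its unit normal, and we regard them as scalars. We have $p=\nabla\phi$, where $\phi$ is the compactly supported angle between $d_*$ and $d$.

By \eqref{weq}, $\int w\,dq$ converges uniformly in $\theta$. The limit does not depend on $\theta$, because $\int_0^\infty p^rdr=-\phi(t,0)$ does not. The integral $\int\rho\psi\,dx$ is conserved by \eqref{ycons}. So \eqref{transfer} shows that the limit is zero.

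Fix $\theta$ with $\Lambda(\theta)>0$. Let $q=\Gamma(s,\xi)$ be the flow of $U/2$ starting at $t=t_0$. Then $|\log\Gamma_\xi|\lesssim s^{1/3}$ and $\p_s(w\Gamma_\xi)=\frac12f\Gamma_\xi$. Hence $w\Gamma_\xi$ converges, uniformly and in $L^1(d\xi)$, at the rate $e^{-\eta s/2}$. Its limit $w_\infty$ is continuous, with
\[
\int w_\infty\,d\xi=0,\qquad\int|w_\infty|\,d\xi=\Lambda(\theta).
\]
So $w_\infty$ takes both signs, and there are $\xi_0<\xi_1$ with
\[
w_\infty(\xi_0)=0,\qquad0<\int_{-\infty}^{\xi_0}|w_\infty|\,d\xi<\int_{-\infty}^{\xi_1}|w_\infty|\,d\xi<\Lambda(\theta).
\]
Along the characteristic $\xi_0$ we have $|w|\lesssim e^{-\eta s/4}$.

\textbf{Step 2. Compression near the zero.} Let $I(s)=\Gamma(s,[\xi_0,\xi_1])$. By Theorem \ref{thm2}, $s^{-1/3}I(s)$ converges to a compact interval inside $\{\mathcal N>0\}$. We know that $2\beta U_\lambda(1,\cdot)\to\mathcal N^2$ in $L^1_{loc}$ and that $\p_qU_\lambda(1,\cdot)\le C$. Hence there are $c_0>0$ and $s_1$ such that
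\[
\beta U\ge c_0s^{-2/3}\qquad\text{on }I(s),\ s\ge s_1 .
\]
The interval $I(s)$ has length $O(s^{1/3})$ and carries a fixed amount of mass. After decreasing $c_0$, we may therefore assume that $|w|^2\ge c_0s^{-2/3}$ somewhere in $I(s)$.

At points of $I(s)$ where $|w|^2\le c_0s^{-2/3}$, the second equation of \eqref{weq} gives
\begin{equation}\label{compress}
U_q\le-\frac{c_0}{2\nu}s^{-2/3}.
\end{equation}
Along characteristics $\frac d{ds}|w|^2=-U_q|w|^2+wf$. For $s_1$ large this is positive whenever $|w|^2=c_0s^{-2/3}$. So a characteristic in $I(s)$ which has reached this decreasing threshold stays above it.

Let $\xi(s)>\xi_0$ be the first label at which $|w|^2\ge c_0s^{-2/3}$. The labels in $[\xi_0,\xi(s))$ were below the threshold throughout $[s_1,s]$. By \eqref{compress} and $\p_s\Gamma_\xi=\frac12U_q\Gamma_\xi$,
\[
\Gamma(s,\xi(s))-\Gamma(s,\xi_0)\lesssim e^{-c_1s^{1/3}},\qquad c_1=\frac{3c_0}{4\nu}.
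\]
Across this interval $w$ changes by $\gtrsim s^{-1/3}$. By the Cauchy--Schwarz inequality,
\[
\int|w_q|^2dq\gtrsim s^{-2/3}e^{c_1s^{1/3}}.
\]

The constants here depend on $\theta$. The set $\{\Lambda>0\}$ is open and nonempty. So for some $c_2>0$ we have $e^{-c_2s^{1/3}}\int|w_q|^2dq\to\infty$ on a set of $\theta$ of positive measure. Fatou's lemma and \eqref{H2} complete the proof.\qed

\begin{thebibliography}{99}
\bibitem{A1} S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, Invent. Math. 145 (2001).
\bibitem{A2} S. Alinhac, An example of blowup at infinity for a quasilinear wave equation, Ast\'erisque 284 (2003).
\bibitem{CW} Y. Cai and W. Wang, Global well-posedness for the three dimensional simplified inertial Ericksen--Leslie systems near equilibrium, J. Funct. Anal. 279 (2020).
\bibitem{C1} G. M. Coclite, M. Colombo, G. Crippa, N. De Nitti, A. Keimer, E. Marconi, L. Pflug and L. V. Spinolo, Ole\u{\i}nik-type estimates for nonlocal conservation laws and applications to the nonlocal-to-local limit, arXiv:2304.01309.
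\bibitem{C2} G. M. Coclite, N. De Nitti, A. Keimer, L. Pflug and E. Zuazua, Long-time convergence of a nonlocal Burgers' equation towards the local N-wave, Nonlinearity 36 (2023).
\bibitem{Er} J. L. Ericksen, Conservation laws for liquid crystals, Trans. Soc. Rheol. 5 (1961).
\bibitem{EVZ} M. Escobedo, J. L. V\'azquez and E. Zuazua, Asymptotic behaviour and source-type solutions for a diffusion-convection equation, Arch. Rational Mech. Anal. 124 (1993).
\bibitem{HZ} D. Hoff and K. Zumbrun, Multi-dimensional diffusion waves for the Navier--Stokes equations of compressible flow, Indiana Univ. Math. J. 44 (1995).
\bibitem{HJLZ1} J. Huang, N. Jiang, Y.-L. Luo and L. Zhao, Small data global regularity for 3-D Ericksen--Leslie's hyperbolic liquid crystal model without kinematic transport, arXiv:1812.08341.
\bibitem{HJLZ2} J. Huang, N. Jiang, Y.-L. Luo and L. Zhao, Small data global regularity and scattering for 3D Ericksen--Leslie compressible hyperbolic liquid crystal model, J. Hyperbolic Differ. Equ.; earlier version arXiv:1905.04884.
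\bibitem{HJZ} J. Huang, N. Jiang and L. Zhao, Almost global well-posedness of Ericksen--Leslie's hyperbolic liquid crystal model for small data in two dimensions, J. Funct. Anal. 288 (2025), 110858.
\bibitem{JL} N. Jiang and Y.-L. Luo, On well-posedness of Ericksen--Leslie's hyperbolic incompressible liquid crystal model, arXiv:1709.06370.
\bibitem{JLT} N. Jiang, Y.-L. Luo and S. Tang, On well-posedness of Ericksen--Leslie's parabolic-hyperbolic liquid crystal model in compressible flow, Math. Models Methods Appl. Sci. 29 (2019).
\bibitem{KMS} S. Katayama, A. Matsumura and H. Sunagawa, Energy decay for systems of semilinear wave equations with dissipative structure in two space dimensions, arXiv:1309.6006.
\bibitem{KS} S. Klainerman and T. C. Sideris, On almost global existence for nonrelativistic wave equations in 3D, Comm. Pure Appl. Math. 49 (1996).
\bibitem{Le} F. M. Leslie, Some constitutive equations for liquid crystals, Arch. Rational Mech. Anal. 28 (1968).
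\bibitem{LO} C. D. Levermore and M. Oliver, Analyticity of solutions for a generalized Euler equation, J. Differential Equations 133 (1997).
\bibitem{Li} H. Lindblad, Global solutions of quasilinear wave equations, Amer. J. Math. 130 (2008).
\bibitem{LP} T.-P. Liu and M. Pierre, Source-solutions and asymptotic behavior in conservation laws, J. Differential Equations 51 (1984).
\bibitem{MN} A. Matsumura and T. Nishida, The initial value problem for the equations of motion of viscous and heat-conductive gases, J. Math. Kyoto Univ. 20 (1980).
\bibitem{W} X. Wang, Global solution of 2D hyperbolic liquid crystal system for small initial data, arXiv:2403.18385.
\bibitem{Y} D. Yu, Global existence for a scalar quasilinear wave equation in two space dimensions beyond the cubic null condition, arXiv:2609.14908.
\end{thebibliography}
\end{document}
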